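\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\0}{\Omega}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title[The Muskat problem with surface tension]{The Muskat problem with surface tension in 2D: global weak solutions and partial regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

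\begin{document}

\begin{abstract}
We study the periodic two-phase Muskat problem with surface tension, for fluids with arbitrary viscosities and densities.
Every initial graph of finite length gives rise to a global weak solution in the class of graphs, which coincides with the smooth solution as long as the latter exists.
Our main result is a partial regularity theorem of Caffarelli--Kohn--Nirenberg type: at every positive time the interface is of class $C^{1+\alpha}$ on an open set of full measure, and the singular points at which the slope is finite form a space-time set of parabolic Hausdorff dimension at most one.
No bound on the slope and no smallness of the data are assumed.
In particular, a classical solution can break down only on a closed null set.
Moreover, the solutions become regular and flatten exponentially in the stable case, while for negative energy their height grows at least linearly along a sequence of times.
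\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and the main results}\label{S1}

The Muskat problem \cite{Mu34} describes two immiscible fluids which move through a porous medium according to Darcy's law.
We consider two-dimensional, horizontally periodic flows and set $\s:=\R/2\pi\Z$.
The fluids occupy the regions $\0_-(t):=[y<f(t,x)]$ and $\0_+(t):=[y>f(t,x)]$ of $\s\times\R$.
They have viscosities $\mu_\pm>0$ and densities $\rho_\pm$, and the surface tension coefficient $\sigma$ is positive.
Let $\chi$ be the characteristic function of $\0_-(t)$, let $g$ be the gravitational acceleration, and put
\[
\mu:=\mu_-\chi+\mu_+(1-\chi),\qquad \Theta:=\frac{g(\rho_--\rho_+)}{\sigma}\in\R,\qquad F(a):=\sqrt{1+a^2}.
\]
After subtracting the hydrostatic pressure of the upper fluid and rescaling, the equations for the interface $f$, the velocity $v\in L_2(\s\times\R)^2$, and the pressure $p$ are
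\begin{equation}\label{P}
\left\{
\begin{aligned}
\dv v=0,\qquad \mu v&=-\nabla p-\Theta\chi e_2&&\text{in $\0_\pm(t)$},\\
p_+-p_-&=\p_x\big(F'(f_x)\big)&&\text{on $[y=f]$},\\
f_t&=v_\pm\cdot(-f_x,1)&&\text{on $[y=f]$},\\
f(0)&=f_0.
\end{aligned}
\right.
\end{equation}
The mean of $f$ is conserved, and we always take it to be zero.

The local theory of \eqref{P} is well developed.
For equal viscosities, Matioc \cite{Ma19} proved well-posedness in $H^s(\R)$, $s\in(2,3)$, instantaneous analyticity, and continuation as long as the $H^s$-norm stays bounded.
Periodic flows with general viscosities are treated in \cite{Ma20}.
The admissible regularity was lowered to subcritical Sobolev spaces in \cite{Ng20,MM23}, and to within a logarithm of the critical Lipschitz class in \cite{CHN26}.
Global classical solutions have been obtained under smallness assumptions, cf. \cite{Ma20,La24} and, for the one-phase problem, \cite{DK26}.

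Much less is known for large data.
The above results require uniform control of the whole interface in a norm which the energy does not provide, and they do not describe the solution at the maximal existence time.
Whether a finite slope excludes singularities is open.
Without surface tension, this question was studied in \cite{CGSV17}, where continuation is proved when the slope is also uniformly continuous.
Weak solutions which need not be graphs were constructed in \cite{Ot98,JKM21} under the additional hypothesis that the energies of the approximations converge; see \cite{HS24} for varifold solutions of the related Mullins--Sekerka flow.
We are not aware of a partial regularity result for \eqref{P}.
There is no comparison principle, and no monotonicity formula is known.

In this paper we develop a large data theory for \eqref{P} which parallels that of Leray \cite{Le34} and Caffarelli, Kohn, and Nirenberg \cite{CKN82} for the Navier--Stokes equations.
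Given $f\in BV(\s)$, we write $Df=f_x\,dx+D^sf$ and let $\0_+$ and $\0_-$ be the open sets lying above both, respectively below both, one-sided limits of $f$.
The length, the energy, and the dissipation are
\[
\cL(f):=\int_\s F(f_x)\,dx+|D^sf|(\s),\qquad \cE(f):=\cL(f)-2\pi+\frac\Theta2\|f\|_2^2,\qquad \cD:=\int_{\s\times\R}\mu|v|^2 .
\]

\begin{defn}\label{D1}
A global weak solution to \eqref{P} consists of $f\in C([0,\infty),L_2(\s))$ with $f(0)=f_0$ and of functions $v$, $p$, $S$ such that, for all $T,K>0$,
\[
\sup_{[0,T]}\cL(f)+\int_0^T\big(\cD+\|S\|_{H^1(\s)}^2+\|p\|^2_{L_2(\s\times(-K,K))}\big)\,dt<\infty,
\]
and such that the following hold.
\begin{itemize}
\item[$(i)$] $\dv v=0$ and $\p_t\chi+\dv(\chi v)=0$ in the sense of distributions.
\item[$(ii)$] For a.e. $t$ we have $|S|\leq1$, $S=F'(f_x)$ a.e., and $S\,D^sf=|D^sf|$.
\item[$(iii)$] For a.e. $t$ we have $\mu v=-\nabla p-\Theta\chi e_2$ in $\0_\pm(t)$, and
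\begin{equation}\label{LY}
\p_y(p+\chi S_x)=-\mu v_2-\Theta\chi\qquad\text{in $\s\times\R$.}
\end{equation}
\end{itemize}
\end{defn}

By $(ii)$, $S$ is the sine of the tangent angle and $S_x$ is the curvature.
Relation \eqref{LY} states that $p_+-p_-=S_x$ at $(x,f(t,x))$ for a.e. $x$.

\begin{thm}[Global existence]\label{MT1}
Let $\mu_\pm>0$ and $\Theta\in\R$.
For each $f_0\in BV(\s)$ with mean zero, \eqref{P} has a global weak solution which satisfies
\begin{equation}\label{EI}
\cE(f(t))+\int_s^t\cD\,d\tau\leq\cE(f(s))\qquad\text{for $s=0$, for a.e. $s>0$, and for all $t\geq s$.}
\end{equation}
If \eqref{P} has a classical solution $\ov f\in C^\infty([0,T]\times\s)$, then $f=\ov f$ on $[0,T]$.
\end{thm}

Throughout the paper we fix $\alpha\in(0,1/2)$.
We use the parabolic distance $\max\{|x-x'|,|t-t'|^{1/3}\}$ and denote by $\cP^1$ the associated one-dimensional Hausdorff measure.
The space-time cylinder has dimension four in this metric.
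A point $(t_0,x_0)$ with $t_0>0$ is \emph{regular} if $f_x$ is $\alpha$-H\"older continuous in a neighborhood of it.
The remaining points form the relatively closed \emph{singular set} $\Sigma$.
We say that the \emph{slope at $(t_0,x_0)$ is at most $M$} if there is $y_0\in\R$ such that
\begin{equation}\label{SL}
|f(t_0,x)-y_0|\leq M|x-x_0|\qquad\text{for a.e. $x$ near $x_0$.}
\end{equation}
This condition concerns one point and one instant.
The following theorem is our main result.

\begin{thm}[Partial regularity]\label{MT2}
The solution constructed in Theorem \ref{MT1} has the following properties.
\begin{itemize}
\item[$(i)$] For every $t>0$, the function $f(t)$ is of class $C^{1+\alpha}$ on an open subset of $\s$ of full measure.
The slice $\{x:(t,x)\in\Sigma\}$ is a null set for all but countably many $t$.
\item[$(ii)$] For all $M,T>0$, the singular points with $t\leq T$ and slope at most $M$ form a set of finite $\cP^1$-measure.
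\item[$(iii)$] Outside a set of times of Hausdorff dimension at most $1/3$, every point at which the slope is finite is regular.
\end{itemize}
\end{thm}

The proof also gives unconditional information about the breakdown of classical solutions.

\begin{cor}[The first singular time]\label{C1}
Let $f\in C^\infty((0,T_+)\times\s)$ be a classical solution to \eqref{P} with $T_+<\infty$.
Then $f(t)$ converges in $L_2(\s)$ as $t\to T_+$, and there is a closed null set $Z\subset\s$ such that $f_x$ extends to a locally $\alpha$-H\"older continuous function on $(0,T_+]\times(\s\setminus Z)$.
\end{cor}

This applies to all the maximal solutions with finite lifespan found in \cite{Ma20}.
For the solutions on the line from \cite{Ma19} see Remark \ref{R:line}.
Our last result describes the behavior for large times.

\begin{thm}[Long-time behavior]\label{MT3}
Let $f$ be the solution constructed in Theorem \ref{MT1}.
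\begin{itemize}
\item[$(i)$] If $\Theta\geq0$, there are $T_*,C,c>0$ such that all points with $t\geq T_*$ are regular and $\|f(t)\|_{C^1}\leq Ce^{-ct}$ for $t\geq T_*$.
\item[$(ii)$] If $\Theta<0$ and $\cE(f_0)<0$, then $\limsup_{t\to\infty}t^{-1}\|f(t)\|_\infty>0$.
\end{itemize}
\end{thm}

When $\Theta<-1$, part $(ii)$ applies to arbitrarily small multiples of $\cos x$.

We point out the limits of these results.
They do not settle the finite slope question in full, since the exceptional set in Theorem \ref{MT2}\,$(ii)$ is not shown to be empty.
Uniqueness is not claimed beyond the smooth lifespan.
Finally, the weak solutions are graphs by construction.
If the interface develops a vertical segment, Definition \ref{D1} does not prescribe the pressure jump across it, and from then on the solution describes an interface which is prevented from overturning.
At almost every time at which $|S|<1$, the interface is a $C^1$-graph and \eqref{P} holds in its usual variational form.
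Corollary \ref{C1} is not affected by this restriction.

Our strategy rests on the fact that a vertical line meets the interface only once.
Integrating Darcy's law along such lines, we bound the curvature and the pressure by the dissipation, with constants which are independent of the slope (Lemma \ref{L:V}).
In Sections \ref{S2} and \ref{S3} this estimate yields global solutions to a regularized problem and allows us to pass to the limit without loss of length.
In Section \ref{S4} it controls the pressure in a local energy identity.
Section \ref{S5} contains a decay estimate for a scale invariant excess.
Here the pressure has no compactness in time, and we separate a part generated by the curvature, which converges strongly, from a remainder which decays at each fixed time.
In Section \ref{S6} we show that the pointwise bound \eqref{SL} and small dissipation force the excess to be small.
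Section \ref{S7} is devoted to Theorem \ref{MT3}.

Several techniques are borrowed.
The blow-up proof of excess decay follows the pattern of \cite{Ev86,Li98}; for related regularity theorems see \cite{KT14} (mean curvature flow) and \cite{OR19} (a surface growth model).
The regularization is analogous to the viscous Cahn--Hilliard equation \cite{NC88}.
The nonlinearity is identified by a convexity argument in the spirit of \cite{LT78}, and the comparison with smooth solutions uses a relative energy as in \cite{FH20}.

\section{A regularized Muskat problem}\label{S2}

We write $I_r:=(-r,r)$ and $I:=I_1$.
The next lemma requires no regularity of the interface.

\begin{lemma}\label{L:V}
Let $K\geq1$, $R:=I\times(-2K,2K)$, and $\chi:={\bf 1}_{[y<f(x)]}$, where $f$ is measurable and $|f|\leq K$.
Assume that $\Pi\in L_2(R)$, $b\in L_2(R)^2$, and $j\in L_2(I)$ satisfy
\[
\nabla\Pi=-b\quad\text{in $R\cap[|y|>K]$},\qquad \p_y(\Pi+\chi j)=-b_2\quad\text{in $R$}.
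\]
Then there are $c_\pm\in\R$ such that, with a universal constant $C$,
\[
\|j-c_++c_-\|_{L_2(I)}+K^{-1/2}\|\Pi-c_+(1-\chi)-c_-\chi\|_{L_2(R)}\leq C\sqrt K\,\|b\|_{L_2(R)}.
\]
The same is true with $I$ replaced by $\s$.
\end{lemma}

\begin{proof}
Let $m_\pm(x)$ be the mean of $\Pi(x,\cdot)$ over $\pm(K,2K)$, and let $c_\pm$ be the mean of $m_\pm$.
Since $\|m_\pm'\|_2\leq K^{-1/2}\|b\|_2$, we have $\|m_\pm-c_\pm\|_2\leq C\|b\|_2$.
The function $\Pi+\chi j$ equals $\Pi$ for $y>K$ and $\Pi+j$ for $y<-K$.
Its oscillation on the vertical segment through $x$ is at most $2\sqrt K\|b(x,\cdot)\|_2$.
This quantity therefore bounds $|\Pi+\chi j-m_+|$, $|\Pi+\chi j-m_--j|$, and $|j-m_++m_-|$.
Squaring and integrating gives the claim.
\end{proof}

Given $\e\in(0,1]$, let $(\mathrm P_\e)$ be the problem obtained from \eqref{P} by replacing the second line with
\[
p_+-p_-=S_x,\qquad S:=F'(f_x)+\e f_{tx}.
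\]
We work with the potential $\phi:=p+\Theta y\chi$.
It satisfies $\mu v=-\nabla\phi$ in $\0_\pm$ and has the jump
\[
q:=\phi_+-\phi_-=S_x-\Theta f.
\]
The kinematic condition is understood in the variational sense, that is
\begin{equation}\label{K}
\int_{\0_\pm}v\cdot\nabla\Psi=\mp\int_\s\Psi(x,f)f_t\,dx\qquad\text{whenever $\nabla\Psi\in L_2(\0_\pm)$.}
\end{equation}
In particular, $\dv v=0$ in $\s\times\R$.
Let $\chi_0:={\bf 1}_{[y<0]}$.
If $\Psi$ is smooth and vanishes on $[y=0]$, then cutting off in $y$ and using \eqref{K} and $\dv v=0$ we get
\begin{equation}\label{K0}
\int_\s\Psi(x,f)f_t\,dx=\int_{\s\times\R}(\chi-\chi_0)\,v\cdot\nabla\Psi .
\end{equation}

\begin{prop}\label{P:reg}
For each $f_0\in C^1(\s)$ with mean zero, $(\mathrm P_\e)$ has a solution $f\in C^1([0,\infty),C^1(\s))$, and
\begin{equation}\label{EE}
\frac{d}{dt}\cE(f)+\cD+\e\|f_{tx}\|_2^2=0.
\end{equation}
For each $T>0$ there is $C_T$, which depends on $f_0$ only through an upper bound for $\cL(f_0)$ and is independent of $\e$, such that
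\begin{equation}\label{AP}
\sup_{[0,T]}\cL(f)+\int_0^T\big(\cD+\e\|f_{tx}\|_2^2+\|S\|_{H^1}^2+\|f_t\|_{H^{-1}}^2\big)\,dt\leq C_T.
\end{equation}
\end{prop}

\begin{proof}
All functions on $\s$ in this paragraph have mean zero.
Given $f\in C^1(\s)$ and $w\in L_2(\s)$, we solve the two Neumann problems \eqref{K} for $\phi_\pm$, with $w$ in place of $f_t$ and $v=-\nabla\phi/\mu$.
Let $B(f)w$ be the jump $\phi_+-\phi_-$, normalized to have mean zero.
Testing with $\phi_\pm$ gives $\langle B(f)w,w\rangle=\cD\geq0$.
The substitution $y\mapsto y-f(x)$ shows that $B:C^1\to\mathcal L(L_2)$ is Lipschitz continuous on bounded sets.
Problem $(\mathrm P_\e)$ now reads
\begin{equation}\label{ODE}
B(f)f_t-\e f_{txx}=\p_x\big(F'(f_x)\big)-\Theta f.
\end{equation}
By the Lax--Milgram lemma, \eqref{ODE} determines $f_t=V(f)\in H^1$, and $V:C^1\to H^1$ is Lipschitz continuous on bounded sets.
Integrating \eqref{ODE} once in $x$, we see that $\e f_{tx}+F'(f_x)$ is a primitive of $B(f)f_t+\Theta f$.
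Hence $V:C^1\to C^1$ is Lipschitz continuous on bounded sets too, and there is a solution which exists as long as $\|f\|_{C^1}$ is bounded.

Testing \eqref{ODE} with $f_t$ yields \eqref{EE}.
Since $\|f\|_\infty\leq\cL(f)$, the choice $\Psi=y$ in \eqref{K0} gives
\[
\Big|\Theta\int_\s ff_t\,dx\Big|\leq|\Theta|\,\|f\|_1^{1/2}\|v\|_2\leq\frac{\cD}2+C\cL(f).
\]
Gronwall's lemma bounds the first three terms in \eqref{AP}, and thus $\|f\|_\infty$.
The bound on $f_t$ follows from \eqref{K}.
Lemma \ref{L:V}, applied to $\phi$, gives $\|q\|_2^2\leq C_T\cD$, because $q$ has mean zero.
Together with $\|S\|_2\leq C+\e\|f_{tx}\|_2$, this completes \eqref{AP}.
Finally, $\e\|f_{tx}\|_\infty\leq1+\|S\|_\infty$ is integrable over bounded time intervals.
The solution is therefore global.
\end{proof}

\section{The limit problem: existence and consistency}\label{S3}

Given $f_0\in BV(\s)$, let $f_{0,n}\to f_0$ be mollifications, so that $\cL(f_{0,n})\leq\cL(f_0)$.
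If $f_0$ is smooth, we take $f_{0,n}:=f_0$.
We choose $\e_n\to0$ with $\e_n\|\p_xf_{0,n}\|_2^2\to0$ and denote by $(f_n,v_n,p_n,S_n)$ the solutions from Proposition \ref{P:reg}.
We normalize $p_n(t)$ to have mean zero on $\s\times I$.
By \eqref{AP} and Lemma \ref{L:V}, along a subsequence and for all $T,K>0$,
\begin{gather*}
f_n\to f\quad\text{in $C([0,T],L_2(\s))$},\qquad S_n\rightharpoonup S\quad\text{in $L_2((0,T),H^1(\s))$},\\
v_n\rightharpoonup v\quad\text{in $L_2((0,T)\times\s\times\R)$},\qquad p_n\rightharpoonup p\quad\text{in $L_2((0,T)\times\s\times(-K,K))$}.
\end{gather*}
We may also assume that the measures
\begin{equation}\label{nu}
\nu_n:=\Big(\int_\R\mu_n|v_n|^2\,dy+\e_n|\p_t\p_xf_n|^2\Big)\,dx\,dt
\end{equation}
converge weakly to a locally finite measure $\nu$ on $[0,\infty)\times\s$.

\begin{lemma}\label{L:min}
Property $(ii)$ of Definition \ref{D1} holds.
Moreover, for all $T>0$,
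\begin{equation}\label{van}
\cL(f_n)\to\cL(f)\quad\text{in $L_1(0,T)$},\qquad \sup_{[0,T]}\e_n\|\p_xf_n\|_2^2\to0.
\end{equation}
\end{lemma}

\begin{proof}
Set $s_n:=F'(\p_xf_n)$.
By \eqref{AP}, $S_n-s_n\to0$ in $L_2$, so $s_n\rightharpoonup S$ and $|S|\leq1$.
The identity $F(a)=aF'(a)+\sqrt{1-F'(a)^2}$ gives
\[
\int_0^T\cL(f_n)\,dt+\frac{\e_n}2\|\p_xf_n(T)\|_2^2=\frac{\e_n}2\|\p_xf_{0,n}\|_2^2+\int_0^T\!\!\int_\s\Big(\sqrt{1-s_n^2}-f_n\p_xS_n\Big)\,dx\,dt.
\]
By concavity, the upper limit of the right-hand side is at most
\[
\int_0^T\Big(\int_\s\sqrt{1-S^2}\,dx+\int_\s S\,dDf\Big)\,dt\leq\int_0^T\cL(f)\,dt.
\]
Here we used that $Sa+\sqrt{1-S^2}\leq F(a)$, with equality only if $S=F'(a)$.
On the other hand, $\cL(f(t))\leq\liminf\cL(f_n(t))$ for each $t$.
Hence equality holds throughout.
This proves $(ii)$, the first claim in \eqref{van}, and $\e_n\|\p_xf_n(T)\|_2^2\to0$ for each $T$.
The last convergence is locally uniform, since by \eqref{AP} the maps $t\mapsto\sqrt{\e_n}\,\p_xf_n(t)\in L_2(\s)$ are equicontinuous.
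\end{proof}

We pass to a further subsequence for which $\cL(f_n(t))\to\cL(f(t))$ for a.e. $t$.
For $m\in\R$ we set
\[
G_m(a):=F(a)-F(m)-F'(m)(a-m).
\]
If $|m|\leq M$, elementary calculus shows that, with $C=C(M)$,
\begin{equation}\label{G}
\begin{gathered}
C^{-1}\min\{|a-m|,|a-m|^2\}\leq G_m(a)\leq\big(F'(a)-F'(m)\big)(a-m),\\
|F'(a)-F'(m)|^2+|F'(a)-F'(m)-F''(m)(a-m)|\leq CG_m(a).
\end{gathered}
\end{equation}

\begin{proof}[Proof of Theorem \ref{MT1}]
\emph{Step 1: Existence.}
Since $\chi_n\to\chi$ boundedly and in measure, property $(i)$ of Definition \ref{D1} and \eqref{LY} pass to the limit.
The inequality \eqref{EI} follows from \eqref{EE} by lower semicontinuity.

It remains to verify Darcy's law.
Let $t$ be such that $\cL(f_n(t))\to\cL(f(t))$.
Then the length measures of the graphs converge weakly on $\s$.
Consequently, if $x_n\to x$, every limit point of $f_n(t,x_n)$ lies between the one-sided limits of $f(t)$ at $x$, since otherwise a fixed amount of length would be lost near $x$.
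Now let $U$ be a ball with rational center and radius, and let $A_j$ be the set of times at which $U$ lies above the graph of $f_n$ for all $n\geq j$.
On $A_j\times U$ the equation $\mu_+v_n=-\nabla p_n$ passes to the limit.
By the preceding observation, a.e. $t$ with $\ov U\subset\0_+(t)$ belongs to some $A_j$.
This proves Darcy's law in $\0_+(t)$, and $\0_-(t)$ is treated in the same way.\medskip

\noindent\emph{Step 2: Comparison with a smooth solution.}
In this step we drop the index $n$.
Let $\ov\phi$ be the potential and $\ov\psi$ the stream function of the smooth solution, so that $\ov v=(\ov\psi_y,-\ov\psi_x)$.
Both are smooth up to the interface on either side, their gradients are $O(e^{-|y|})$, and $\ov\psi$ is continuous.
We set
\[
d:=f-\ov f,\qquad E:=\int_\s G_{\ov f_x}(f_x)\,dx.
\]
As $E$ is bounded on $[0,T]$, \eqref{G} gives $\|d\|_\infty\leq\|d_x\|_1\leq C\sqrt E$.
With $\ov S:=F'(\ov f_x)$ we compute
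\begin{align}
\dot E&=\int_\s\big(F'(f_x)-\ov S\big)d_{tx}\,dx+\int_\s\ov f_{tx}\big(F'(f_x)-\ov S-F''(\ov f_x)d_x\big)\,dx\nonumber\\
&\leq-\int_\s(q-\ov q)d_t\,dx-\Theta\int_\s d\,d_t\,dx+C(E+\e),\label{RE}
\end{align}
where we used \eqref{G} and $-\e f_{tx}d_{tx}\leq\e\ov f_{tx}^2/4$.

Let $d^*$ be the smallest $1$-Lipschitz function above $d$, and $d_*$ the largest one below $d$.
If $d^*(x)>d(x)$, then $d(x')-d(x)>|x-x'|$ for some $x'$.
In this case the maximal function of $|d_x|{\bf 1}_{[|d_x|>1/2]}$ exceeds $1/2$ at $x$.
The weak type inequality and \eqref{G} show that $[d^*>d]$ has measure at most $CE$.
Almost everywhere on $[d^*=d]$ we have $d^*_x=d_x$ and $|d_x|\leq1$.
The same applies to $d_*$, and so
\[
\int_\s\big(|\p_xd^*|^2+|\p_xd_*|^2+d^*-d_*\big)\,dx\leq CE.
\]
The Lipschitz function $h(x,y):=\max\{d_*(x),\min\{y-\ov f(x),d^*(x)\}\}$ thus satisfies
\begin{equation}\label{h}
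h(x,f(x))=d(x),\qquad \|h\|_\infty^2+\int_{\s\times\R}e^{-2|y|}|\nabla h|^2\leq CE.
\end{equation}
The map $\Lambda(x,y):=(x,y-h(x,y))$ sends $(x,f(x))$ to $(x,\ov f(x))$, and it sends $\0_\pm$ into the closure of the corresponding phase of the smooth solution.
We put
\[
\wt\phi_\pm:=\ov\phi_\pm\circ\Lambda,\qquad \wt\psi:=\ov\psi\circ\Lambda,\qquad \wt v:=(\wt\psi_y,-\wt\psi_x).
\]
Then $\wt\phi$ has the jump $\ov q$ across the graph of $f$.
The flux of $\wt v$ through this graph is $-\p_x[\ov\psi(x,\ov f)]=\ov f_t$.
By the chain rule, $|\mu\wt v+\nabla\wt\phi|\leq Ce^{-|y|}|\nabla h|$ in $\0_\pm$.
Hence \eqref{K} and \eqref{h} give
\[
\int_\s(q-\ov q)d_t\,dx=-\sum_\pm\int_{\0_\pm}(v-\wt v)\cdot\nabla(\phi-\wt\phi)\geq\int_{\s\times\R}\mu|v-\wt v|^2-C\sqrt E\,\|v-\wt v\|_2.
\]
Testing \eqref{K} and its analogue for $\wt v$ with $h$, cut off for large $|y|$, we also get $|\int_\s d\,d_t\,dx|\leq C\sqrt E\,\|v-\wt v\|_2$.
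Now \eqref{RE} yields $\dot E\leq C(E+\e)$.
Since $E(0)=0$, we conclude that $f_n\to\ov f$ on $[0,T]$.
\end{proof}

\section{Local estimates}\label{S4}

Given $(t_0,x_0,y_0)$ and $r\in(0,1]$, we say that we work \emph{at scale $r$} when we replace $f$, $v$, $p$, $\Theta$, $\e$ by
\[
\frac{f(t_0+r^3t,x_0+rx)-y_0}{r},\qquad r^2v,\qquad rp,\qquad r^2\Theta,\qquad r^{-3}\e,
\]
the arguments of $v$ and $p$ being transformed accordingly.
The equations keep their form, and the measure \eqref{nu} is divided by $r$.
In Sections \ref{S4} and \ref{S5}, a \emph{solution} is a rescaled solution to $(\mathrm P_\e)$, considered for $x\in I$ and on a compact time interval.
The influence of the regularization is measured by
\[
\omega:=\sup_t\sqrt\e\,\big(1+\|f_x(t)\|_{L_2(I)}\big).
\]
Passing to scale $r$ multiplies $\omega$ by at most $r^{-2}$.
By \eqref{van}, $\omega\to0$ at each fixed scale along the sequence $(f_n)$.

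\begin{lemma}\label{L:loc}
Consider a solution with $|f|\leq K$ on $I$, where $K\geq1$.
Let $\ell$ be an affine function of $x$ with slope $m$, and set $R:=I\times(-2K,2K)$,
\[
S^m:=S-F'(m),\qquad N^2:=\|v\|_{L_2(R)}^2+\e\|f_{tx}\|_{L_2(I)}^2+K\Theta^2.
\]
Let $\zeta$ be the fourth power of a function in $C_0^\infty(I,[0,1])$.
Then, with norms taken over $I$ or $R$ and with $C=C(\zeta,\mu_\pm)$,
\begin{gather}
\|f_t\|_{H^{-1}}\leq C\sqrt KN,\qquad \|S_x\|_2+K^{-1/2}\inf_{c\in\R}\|p-c\|_2\leq C\big(\sqrt KN+\|S^m\|_2\big),\label{La}\\
\frac d{dt}\int\zeta G_m(f_x)\,dx\leq C\big(KN^2+\sqrt KN\|S^m\|_2\big),\label{Lb}\\
\begin{split}
&\frac d{dt}\int\zeta G_m(f_x)\,dx+\int\zeta\Big(\frac12\int_{-K}^K\mu|v|^2\,dy+\e f_{tx}^2\Big)dx\\
&\hspace{4cm}\leq C\Big(\inf_{c\in\R}\|p-c\|_2^2+K\|S^m\|_{H^1}^2+K\Theta^2\Big),
\end{split}\label{Lc}\\
\int\zeta G_m(f_x)\,dx\leq-\int(\zeta S^m)_x(f-\ell)\,dx+C(1+|m|)\,\omega N.\label{Ld}
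\end{gather}
\end{lemma}

\begin{proof}
Let $\eta=\eta(y)$ be a cut-off function which equals $1$ on $[-K,K]$, is supported in $(-2K,2K)$, and satisfies $|\eta'|\leq C\sqrt\eta/K$.
By \eqref{K},
\begin{equation}\label{K1}
\int\xi f_t\,dx=\int_R\chi v\cdot\nabla(\xi\eta)\qquad\text{for $\xi\in H^1_0(I)$},
\end{equation}
which gives the first estimate in \eqref{La}.
We next apply Lemma \ref{L:V} with $\Pi=p$, $j=S_x$, and $b=\mu v+\Theta\chi e_2$.
Testing $S_x$ against a fixed function of integral one, we find $|c_+-c_-|\leq C(\sqrt KN+\|S^m\|_2)$.
The second estimate in \eqref{La} follows.

Choosing $\Psi=\zeta\eta(p_\pm-c)$ in \eqref{K}, we get
\[
\int_R\zeta\eta\mu|v|^2=\int\zeta S_xf_t\,dx+\int_R(p-c)\,v\cdot\nabla(\zeta\eta)-\Theta\int_R\zeta\eta\chi v_2.
\]
We integrate by parts in the first term on the right and use \eqref{K1} with $\xi=\zeta'S^m$.
The result is the local energy identity
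\[
\frac d{dt}\int\zeta G_m(f_x)\,dx+\int_R\zeta\eta\mu|v|^2+\e\int\zeta f_{tx}^2\,dx
=\int_Rv\cdot\Big((p-c)\nabla(\zeta\eta)-\chi\nabla(\zeta'S^m\eta)-\Theta\zeta\eta\chi e_2\Big).
\]
Since $|\zeta'|+|\zeta''|\leq C\sqrt\zeta$, the integrand on the right is bounded by
\[
C\sqrt{\zeta\eta}\,|v|\,\big(|p-c|+|S^m|+|S_x|+|\Theta|\big).
\]
Young's inequality gives \eqref{Lc}, and H\"older's inequality together with \eqref{La} gives \eqref{Lb}.
Finally, \eqref{Ld} follows by integrating $G_m(f_x)\leq(S^m-\e f_{tx})(f-\ell)_x$ against $\zeta$.
\end{proof}

\section{Decay of the excess}\label{S5}

Let $M\geq1$ and $K:=M+1$.
For an affine function $\ell$ with slope $m$ we define the scale invariant excess
\begin{align*}
X(r,\ell):={}&\sup_{-r^3\leq t\leq0}\Big(\frac1r\int_{I_r}G_m(f_x)\,dx+\frac1{r^2}\|f-\ell\|_{L_\infty(I_r)}^2\Big)\\
&+\frac1r\int_{-r^3}^0\int_{I_r}\Big(\int_{|y-\ell(0)|<2Kr}|v|^2\,dy+\e f_{tx}^2\Big)\,dx\,dt.
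\end{align*}
We write $Q_r:=(-r^3,0)\times I_r$, and $B_r$ is the disc of radius $r$ about the origin of the $(x,y)$-plane.
In this section $C$ depends only on $M$ and $\mu_\pm$.
We begin with the linearized problem.

\begin{lemma}\label{L:lin}
Let $|m|\leq M$, $a:=F''(m)$, $\chi:={\bf 1}_{[y<mx]}$, and $R:=I\times(-2K,2K)$.
Let $u\in L_2((-1,0),H^2(I))$ and $w,P\in L_2((-1,0)\times R)$ have norms at most $C$.
Assume that, for a.e. $t$,
\[
\dv w=0\quad\text{in $R$},\qquad \mu w=-\nabla P\quad\text{for $y\neq mx$},\qquad P_+-P_-=au_{xx}\quad\text{on $[y=mx]$},
\]
and that $u_t=w\cdot(-m,1)$ on $[y=mx]$.
Then there is $\theta_0=\theta_0(M)>0$ such that $c_0:=u(0,0)$ and $\beta:=u_x(0,0)$ are bounded by $C$ and, for $\theta\leq\theta_0$,
\begin{gather}
|u-c_0-\beta x|\leq C\theta^{3/2},\qquad|u_x-\beta|\leq C\theta,\qquad|u_{xx}|\leq C\qquad\text{in $Q_{4\theta}$},\label{lin1}\\
\int_{-8\theta^3}^0\inf_{c\in\R}\|P-c\|_{L_2(V_\theta)}^2\,dt\leq C\theta^4,\qquad V_\theta:=I_{2\theta}\times I_{5K\theta}.\label{lin2}
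\end{gather}
\end{lemma}

\begin{proof}
We first recall a standard fact.
Suppose that $P^*\in H^1(B_r)$ solves $\dv(\mu^{-1}\nabla P^*)=0$, and let $\varrho$ be the reflection in the line $[y=mx]$.
On this line, the harmonic functions $P^*_+-P^*_-\circ\varrho$ and $\mu_+^{-1}P^*_++\mu_-^{-1}P^*_-\circ\varrho$ have zero Dirichlet and zero Neumann data, respectively.
Both $P^*_\pm$ therefore extend harmonically to $B_r$, and
\begin{equation}\label{tr}
\|P^*_\pm\|_{C^k(B_{r/2})}\leq C_{k,r}\|P^*\|_{L_2(B_r)}\qquad\text{for all $k$.}
\end{equation}

Choose $\xi\in C_0^\infty(I)$ with $\xi=1$ on $I_{3/4}$.
On the two sides of the line, let $\wt P_\pm$ be $\pm\mu_\pm/(\mu_++\mu_-)$ times the Poisson integral of $a(\xi u)_{xx}$.
The field $-\nabla\wt P/\mu$ has the same flux from both sides, namely $-\gamma|D|^3(\xi u)$ with $\gamma:=a/(\mu_++\mu_-)$.
Thus \eqref{tr} applies to $P-\wt P$ in $B_{2/3}$.
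For some $\rho=\rho(M)>0$ we obtain
\[
u_t+\gamma|D|^3(\xi u)=h\quad\text{in $(-1,0)\times I_\rho$},\qquad \|h\|_{L_2((-1,0),H^k(I_\rho))}\leq C_k\quad\text{for all $k$.}
\]
If $\xi_1(t,x)$ is a cut-off function supported in $(-1,0]\times I_\rho$, then
\[
(\p_t+\gamma|D|^3)(\xi_1u)=u\,\p_t\xi_1+\xi_1h+\gamma\big[|D|^3,\xi_1\big](\xi u).
\]
The commutator has order two, and its kernel is smooth off the diagonal.
If $u\in L_2(H^k)$ near the support of $\xi_1$, the right-hand side is therefore in $L_2(H^{k-2}(\R))$.
Plancherel's theorem then gives $\xi_1u\in L_2(H^{k+1})\cap H^1(H^{k-2})$.
By induction, $u$ is bounded in $H^1((-1/2,0),C^4(I_{\rho/2}))$, and \eqref{lin1} follows.

It also follows that, on either side of the line, $\nabla\wt P$ and hence $\nabla P$ are bounded in $L_2((-1/2,0),L_\infty(B_{\rho/4}))$.
As the jump of $P$ is bounded there, we get \eqref{lin2}.
\end{proof}

\begin{prop}\label{P:dec}
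There are $\theta\in(0,1/4)$, $\lambda_0\in(0,1)$, and $C_0>0$ with the following property.
If a solution satisfies
\[
|m|\leq M,\qquad 0<\lambda\leq\lambda_0,\qquad X(1,\ell)\leq\lambda^2,\qquad |\Theta|+\omega\leq\lambda_0\lambda,
\]
then there is an affine function $\ell'$ with slope $m'$ such that $|m'-m|\leq C_0\lambda$ and $X(\theta,\ell')\leq\theta^{2\alpha}\lambda^2$.
\end{prop}

\begin{proof}
We fix $\theta\leq\theta_0$ so small that $V_\theta\subset B_{1/4}$.
Consider any sequence of solutions with
\[
X(1,\ell_n)\leq\lambda_n^2\to0,\qquad\frac{|\Theta_n|+\omega_n}{\lambda_n}\to0,\qquad\ell_n(x)=m_nx,\qquad |m_n|\leq M.
\]
We show that, along a subsequence, there are $\ell_n'$ with $|m_n'-m_n|\leq C\lambda_n$ and
\begin{equation}\label{goal}
\limsup_{n\to\infty}\lambda_n^{-2}X(\theta,\ell_n')\leq C\theta,
\end{equation}
where $C$ is independent of $\theta$.
Since $2\alpha<1$, the proposition then follows by choosing $\theta$ small and arguing by contradiction.\medskip

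\noindent\emph{Step 1: The limit.}
We may assume that $m_n\to m$.
With $c_n(t)$ the mean of $p_n(t)$ over $R=I\times(-2K,2K)$, we set
\[
u_n:=\frac{f_n-\ell_n}{\lambda_n},\qquad w_n:=\frac{v_n}{\lambda_n},\qquad P_n:=\frac{p_n-c_n}{\lambda_n},\qquad Z_n:=\frac{S_n-F'(m_n)}{\lambda_n}.
\]
By \eqref{G} and \eqref{La}, the following are bounded by $C$: $u_n$ in $L_\infty(W^1_1)$, $\p_tu_n$ in $L_2(H^{-1})$, $Z_n$ in $L_2(H^1)$, and $w_n$, $P_n$ in $L_2$.
Along a subsequence, $u_n\to u$ in $C([-1,0],L_2(I))$, and $Z_n$, $w_n$, $P_n$ have weak limits $Z$, $w$, $P$.
The second line of \eqref{G} gives
\begin{equation}\label{Zn}
Z_n-F''(m_n)\p_xu_n\to0\qquad\text{in $L_2((-1,0),L_1(I))$},
\end{equation}
so that $Z=au_x$.
The graphs converge uniformly to the line $[y=mx]$.
Passing to the limit in Darcy's law, in \eqref{LY}, and in \eqref{K1}, we see that Lemma \ref{L:lin} applies to $(u,w,P)$.
We put $\ell_n'(x):=\ell_n(x)+\lambda_n(c_0+\beta x)$.\medskip

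\noindent\emph{Step 2: Strong convergence of the curvature.}
Let $h\in(0,1/2)$ and $b_n:=\mu_nw_n+\lambda_n^{-1}\Theta_n\chi_ne_2$.
For large $n$, \eqref{LY} yields
\[
\p_xZ_n(x)=P_n(x,mx+h)-P_n(x,mx-h)+\int_{mx-h}^{mx+h}b_n\cdot e_2\,dy.
\]
The function $P_n$ is harmonic for $|y-mx|>h/2$.
The first two terms are therefore bounded in $L_2((-1,0),H^1(I_{3/4}))$ by a constant $C_h$, while the last one is bounded in $L_2(Q_1)$ by $C\sqrt h$.
Thus $\p_xZ_n$ differs from its mollification in $x$ at a small scale $k$ by at most $C_hk+C\sqrt h$ in $L_2((-1,0)\times I_{1/2})$.
For fixed $k$ the mollifications converge strongly, by \eqref{Zn} and the convergence of $u_n$.
Letting $n\to\infty$, $k\to0$, and $h\to0$, we obtain
\begin{equation}\label{str}
\p_xZ_n\to Z_x=au_{xx}\qquad\text{in $L_2((-1,0)\times I_{1/2})$.}
\end{equation}

\noindent\emph{Step 3: The pressure.}
Let $Y_n(t)$ be one plus the sum of the spatial $L_2$-norms of $w_n$, $w$, $P_n$, $P$, $\p_xZ_n$, and $Z_x$.
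Then $\|Y_n\|_{L_2(-1,0)}\leq C$.
We claim that there are $C_1=C_1(M,\mu_\pm)$ and $A>0$ such that, for all $n\geq A$ and a.e. $t$,
\begin{equation}\label{pr}
\inf_{c\in\R}\|P_n-P-c\|_{L_2(V_\theta)}\leq C_1\theta^2Y_n+A\|\p_xZ_n-Z_x\|_{L_2(I_{1/2})}.
\end{equation}
Suppose that this fails for $A=j$, $n=n_j\geq j$, and $t=t_j$, for every $j\in\mathbb N$.
Then, at these times, $(\p_xZ_n-Z_x)/Y_n\to0$ in $L_2(I_{1/2})$.
The functions $(P_n-P)/Y_n$ are bounded in $L_2(R)$ and harmonic away from the line.
Integrating \eqref{LY} in $y$, we see that their $L_2$-norm on the strip $[|y-mx|<h]$ is at most $C\sqrt h$.
A subsequence therefore converges strongly in $L_2(B_{1/2})$ to a function $P^*$ with $\|P^*\|_2\leq1$.
If $w^*$ is a weak limit of $(w_n-w)/Y_n$, then $\dv w^*=0$ and $\mu w^*=-\nabla P^*$ off the line.
By \eqref{LY}, $P^*$ has no jump.
Now \eqref{tr} gives $\inf_c\|P^*-c\|_{L_2(V_\theta)}\leq C\theta^2$, which is a contradiction if $C_1>C$.

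Combining \eqref{pr}, \eqref{str}, and \eqref{lin2}, we get
\begin{equation}\label{pr2}
\limsup_{n\to\infty}\int_{-8\theta^3}^0\inf_{c\in\R}\|P_n-c\|_{L_2(V_\theta)}^2\,dt\leq C\theta^4.
\end{equation}

\noindent\emph{Step 4: The excess at scale $\theta$.}
We use \eqref{Ld} with $\ell_n'$ and with a cut-off function supported in $I_{4\theta}$ which equals $1$ on $I_{2\theta}$.
We divide by $\lambda_n^2$ and integrate in time.
The last term in \eqref{Ld} disappears in the limit, since $\omega_n/\lambda_n\to0$.
Moreover, $(S_n-F'(m_n'))/\lambda_n\rightharpoonup a(u_x-\beta)$ in $L_2(H^1)$, and $u_n$ converges strongly.
Hence, by \eqref{lin1},
\begin{equation}\label{tilt}
\limsup_{n\to\infty}\lambda_n^{-2}\int_{Q_{2\theta}}G_{m_n'}(\p_xf_n)\leq a\int_{Q_{4\theta}}|u_x-\beta|^2\leq C\theta^6.
\end{equation}
In view of \eqref{G}, the same bound holds with $|S_n-F'(m_n')|^2$ as integrand on the left.

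We now apply \eqref{Lc} at scale $2\theta$, with $y_0=\ell_n'(0)$ and $\zeta=1$ on $I_{1/2}$.
This is allowed for large $n$, and the corresponding rectangle is contained in $V_\theta$.
We integrate from a time in $(-8\theta^3,-\theta^3)$ at which $\int_{I_{2\theta}}G_{m_n'}(\p_xf_n)\,dx$ does not exceed its mean over this interval.
It follows that all terms in $X(\theta,\ell_n')$, except for the one with the $L_\infty$-norm, are bounded by a multiple of
\[
\theta^{-4}\int_{Q_{2\theta}}\Big(G_{m_n'}(\p_xf_n)+|S_n-F'(m_n')|^2+\theta^2|\p_xS_n|^2\Big)
+\theta^{-3}\int_{-8\theta^3}^0\inf_c\|p_n-c\|_{L_2(V_\theta)}^2\,dt+\Theta_n^2.
\]
By \eqref{tilt}, \eqref{str}, \eqref{lin1}, and \eqref{pr2}, this is at most $(C\theta+o(1))\lambda_n^2$.

For the remaining term, \eqref{G} and the estimate just proved give, uniformly for $t\in[-\theta^3,0]$,
\[
\int_{I_\theta}|\p_xf_n-m_n'|\,dx\leq(C\theta^{3/2}+o(1))\lambda_n.
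\]
The mean of $|f_n-\ell_n'|$ over $I_\theta$ obeys the same bound, by \eqref{lin1} and the convergence of $u_n$.
Hence so does $\|f_n-\ell_n'\|_{L_\infty(I_\theta)}$, and \eqref{goal} is proved.
\end{proof}

\begin{cor}\label{C:it}
There is $\lambda_1=\lambda_1(M,\alpha,\mu_\pm)>0$ with the following property.
Let $f_n$ be solutions with $|\Theta|\leq\lambda_1^2/2$, $\omega_n\to0$, and $f_n\to f$ in $C([-1,0],L_2(I))$.
If $X(1,\ell_n)\leq\lambda_1^2$ and $|m_n|\leq M-1$ for all large $n$, then for each $r\in(0,1]$ there is an affine function $\ell_r$ with
\[
|f-\ell_r|\leq Cr^{1+\alpha}\qquad\text{a.e. in $Q_r$,}
\]
where $C$ depends only on $M$, $\alpha$, and $\mu_\pm$.
\end{cor}

\begin{proof}
Choose $\lambda_1\leq\lambda_0$ with $C_0\lambda_1\leq1-\theta^\alpha$.
Given $j\in\mathbb N$ and $n$ large, we apply Proposition \ref{P:dec} successively at the scales $\theta^i$, $0\leq i<j$, with $\lambda=\theta^{i\alpha}\lambda_1$.
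The slopes remain bounded by $M$.
We obtain affine functions $\ell_{n,j}$ with $|f_n-\ell_{n,j}|\leq\lambda_1\theta^{j(1+\alpha)}$ in $Q_{\theta^j}$.
It remains to let $n\to\infty$.
\end{proof}

If this conclusion holds at all points of a cylinder, with a uniform constant, then $f_x$ is $\alpha$-H\"older continuous in that cylinder.
This is Campanato's argument: one compares the affine functions belonging to nested cylinders.

\section{The regularity criterion}\label{S6}

We return to the sequence $(f_n)$, its limit $f$, and the measure $\nu$ from Section \ref{S3}.
Given $t_0>0$, $x_0\in\s$, and $t^*\in\{t_0,\infty\}$, we set
\[
J_r:=(t_0-r^3,t_0+r^3)\cap(0,t^*),\qquad Q_r^*:=J_r\times(x_0-r,x_0+r).
\]
The choice $t^*=t_0$ gives backward cylinders, and $t^*=\infty$ gives neighborhoods of $(t_0,x_0)$.

\begin{prop}\label{P:crit}
For each $M\geq1$ there is $\delta=\delta(M,\alpha,\mu_\pm)>0$ with the following property.
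If the slope at $(t_0,x_0)$ is at most $M$ and
\begin{equation}\label{CKN}
\limsup_{r\to0}\frac{\nu(Q_r^*)}r<\delta^2,
\end{equation}
then $f_x$ is $\alpha$-H\"older continuous in $Q_r^*$ for some $r>0$.
\end{prop}

\begin{proof}
The constants $C$ in this proof depend only on $M$ and $\mu_\pm$, and $\delta\leq1$.
We rescale about $(t_0,x_0,y_0)$, with $y_0$ as in \eqref{SL}.
At each small scale we have $|f(0)|\leq M$ on $I$.
We let $J$ be a compact subinterval of the rescaled interval $J_r$.
We take it so large that it contains $[-1/2,-1/8]$ and a time $t'$ with $\|f(t')\|_{L_1(I)}<2M+1$.
For large $n$, \eqref{CKN} gives
\begin{equation}\label{sm}
\int_J\big(\|v_n\|_{L_2(I\times\R)}^2+\e_n\|\p_t\p_xf_n\|_{L_2(I)}^2\big)\,dt\leq C\delta^2.
\end{equation}
We omit the index $n$ in the estimates below.
They hold for $n$ large, depending on the scale and on $J$.\medskip

\noindent\emph{Step 1: The length is bounded at all small scales.}
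Working at scale $r$, we define
\[
L(r):=\sup_J\ \limsup_{n\to\infty}\ \sup_{t\in J}\int_IF(\p_xf_n)\,dx.
\]
By \eqref{AP}, $rL(r)$ is bounded.
Let $K:=L(r)+1$.
Then the oscillation of $f(t)$ on $I$ is at most $K$ for $t\in J$.

Let $\zeta$ be as in Lemma \ref{L:loc}, with $\zeta=1$ on $I_{3/4}$.
The function $\Psi:=\zeta(x)F'(y)$ satisfies $|\nabla\Psi|\leq C\sqrt\zeta$, and so \eqref{K0} yields
\[
\Big|\frac d{dt}\int\zeta F(f)\,dx\Big|\leq C\|v\|_{L_2(I\times\R)}\Big(\int\zeta F(f)\,dx\Big)^{1/2}.
\]
Integrating from $t'$ and using \eqref{sm}, we find that $\|f(t)\|_{L_1(I_{3/4})}\leq C$ on $J$.
It is essential that this bound is independent of $K$.
Consequently,
\begin{equation}\label{ht}
\|f(t)\|_{L_\infty(I)}\leq CK,\qquad\|f(t)\|_{L_2(I_{3/4})}\leq C\sqrt K\qquad\text{for $t\in J$.}
\end{equation}
We can thus use Lemma \ref{L:loc} with height $CK$.
At scale $r$ we have $K\Theta^2=O(r^3)$, so that $\int_JN^2\,dt\leq C\delta^2$ for small $r$.
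Also, $\|S\|_2\leq C(1+N)$, and \eqref{La} gives $\|S\|_{H^1}\leq C(1+\sqrt KN)$.

Choose $t_1\in[-1/2,-1/8]$ with $N(t_1)\leq C\delta$.
Let $\zeta_1$ be as in Lemma \ref{L:loc}, supported in $I_{3/4}$ and equal to $1$ on $I_{1/2}$.
From \eqref{Ld} with $\ell=0$ and from \eqref{ht} we get
\[
\int\zeta_1G_0(f_x)\,dx\leq C(\delta K+\sqrt K)\qquad\text{at $t=t_1$.}
\]
By \eqref{Lb}, this estimate persists, with a larger $C$, for all $t\in J$ with $t\geq t_1$.
Since $F=G_0+1$, we conclude that
\[
L(r/2)\leq C(\delta K+\sqrt K)\leq\frac{L(r)}2+C
\]
for all small $r$, provided that $\delta$ is small.
Iterating, we find that $\limsup_{r\to0}L(r)\leq C$.
Recalling \eqref{ht}, there is $K_0=K_0(M,\mu_\pm)\geq1$ such that, at every sufficiently small scale,
\begin{equation}\label{bd}
\|f(t)\|_{L_\infty(I)}+\int_IF(f_x(t))\,dx\leq K_0\qquad\text{for $t\in J$.}
\end{equation}

\noindent\emph{Step 2: The excess is small at some scale.}
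Let $\tau\in(0,1/2)$ be a small number, to be chosen, and let $r$ be small.
If $\delta$ is small in terms of $\tau$, then at scale $r$ there is a time $t_1\in[-\tau^3/2,-\tau^3/8]$ with $N(t_1)\leq1$.
By \eqref{La} and \eqref{bd}, $\|S(t_1)\|_{H^1(I)}\leq C$.
We now pass to the scale $\tau r$.
There we have $t_1\in[-1/2,-1/8]$, $N(t_1)\leq1$, and
\[
\|S(t_1)-s\|_{H^1(I)}\leq C\sqrt\tau,\qquad s:=S(t_1,0).
\]
As $\|\e f_{tx}(t_1)\|_2\leq\sqrt\e\to0$, it follows that $\|F'(f_x(t_1))-s\|_2\leq C\sqrt\tau$.
By \eqref{bd}, $|f_x(t_1)|\leq K_0$ on a subset of $I$ of measure at least one.
Hence, if $\tau$ is small, $s=F'(m)$ for some $m$ with $|m|\leq2K_0$.

Now \eqref{Ld} and \eqref{bd} give $\int\zeta_1G_m(f_x)\,dx\leq C\sqrt\tau$ at $t=t_1$.
Using \eqref{Lb} and $\|S^m\|_2\leq C(1+N)$, we obtain
\[
\int_{I_{1/2}}G_m(f_x)\,dx\leq C(\sqrt\tau+\delta)\qquad\text{for $t\in J$, $t\geq t_1$.}
\]
By \eqref{G}, this bounds the oscillation of $f(t,x)-mx$ on $I_{1/2}$ by $C(\sqrt\tau+\delta)^{1/2}$.
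By \eqref{La}, a fixed smooth average of $f(t)$ over $I_{1/2}$ varies by at most $C\delta$ on $J$.
Thus there is one affine function $\ell$ with slope $m$ such that $|f-\ell|^2\leq C(\sqrt\tau+\delta)$ on $I_{1/2}$ for all these $t$.

Together with \eqref{sm}, this shows that the excess of $f_n$ is at most $C(\sqrt\tau+\delta)$ in every backward cylinder of radius $1/8$ whose vertex $(t,x)$ satisfies $t\in J$, $t\geq-1/16$, and $|x|\leq1/8$.
We choose first $\tau$, then $\delta$, and finally $r$ so small that Corollary \ref{C:it}, with $2K_0+1$ in place of $M$, applies in all these cylinders.
The constants are independent of $J$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT2}]
$(i)$ Fix $t_0>0$ and $\delta>0$.
By Vitali's covering lemma, the set of $x_0$ at which \eqref{CKN} fails has Lebesgue measure at most $C\delta^{-2}\nu(J_r\times\s)$, for every small $r$.
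This bound tends to zero as $r\to0$ when $t^*=t_0$.
It also tends to zero when $t^*=\infty$, unless $t_0$ is one of the countably many times with $\nu(\{t_0\}\times\s)>0$.
Since $f(t_0)\in BV(\s)$, the slope is finite at a.e. $x_0$.
Both assertions now follow from Proposition \ref{P:crit}.
For the first one we use that $f\in C([0,\infty),L_2(\s))$, so that the H\"older estimate in a backward cylinder extends to $t=t_0$.

$(ii)$ At the points in question, \eqref{CKN} fails for $t^*=\infty$ and the constant $\delta$ associated with $\max\{M,1\}$.
For small $r$ the sets $Q_r^*$ are parabolic balls.
Vitali's lemma bounds the $\cP^1$-measure of these points by $C\delta^{-2}\nu([0,T+1]\times\s)$.

$(iii)$ A parabolic ball of radius $r$ projects onto a time interval of length $2r^3$.
Each set in $(ii)$ therefore projects onto a set of finite $1/3$-dimensional Hausdorff measure.
We take the union over $M,T\in\mathbb N$.
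\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
Apply Theorem \ref{MT1} with the initial datum $f(T_+/2)$.
The resulting weak solution agrees with $f$ on $[T_+/2,T_+)$ and is continuous with values in $L_2(\s)$.
By the proof of Theorem \ref{MT2}\,$(i)$ with $t^*=t_0=T_+$, the function $f_x$ is H\"older continuous in a backward cylinder at $(T_+,x_0)$ for a.e. $x_0$.
The set of all such $x_0$ is open, and we let $Z$ be its complement.
\end{proof}

\begin{rem}\label{R:line}
Periodicity is not used in Sections \ref{S4} and \ref{S5} or in Proposition \ref{P:crit}, and the arguments there remain valid for a constant sequence of classical solutions, with $\e=0$ and $t^*=t_0$.
They require only that the local length and the time integral of the dissipation are bounded up to $t_0$.
When $\Theta\geq0$, the energy identity provides these bounds for the solutions on the line in \cite[Theorem 1.2]{Ma19}.
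Hence Corollary \ref{C1} holds for them too, with $\R$ in place of $\s$ and with convergence in $L_{2,\rm loc}(\R)$.
\end{rem}

\section{Long-time behavior}\label{S7}

\begin{proof}[Proof of Theorem \ref{MT3}]
Let $H:=\|f\|_\infty$ and $q:=S_x-\Theta f$.
By Definition \ref{D1}\,$(iii)$, Lemma \ref{L:V} applies for a.e. $t$ to $\phi=p+\Theta y\chi$, with $j=q$, $b=\mu v$, and $K=1+H$.
As $q$ has mean zero,
\begin{equation}\label{qq}
\|q\|_2^2\leq C(1+H)\cD,\qquad \int_\s qf\,dx=-\int_\s S\,dDf-\Theta\|f\|_2^2.
\end{equation}
From Definition \ref{D1}\,$(ii)$ and $F(a)-1\leq aF'(a)\leq\min\{2(F(a)-1),F(a)\}$ we obtain
\begin{equation}\label{SD}
\cL(f)-2\pi\leq\int_\s S\,dDf\leq\min\big\{2(\cL(f)-2\pi),\cL(f)\big\}.
\end{equation}

$(i)$ Here $0\leq\cE(f)\leq\cE(f_0)$, and \eqref{G} gives $H^2\leq C\cE(f)$.
By \eqref{qq} and \eqref{SD},
\[
\cE(f)\leq\|q\|_2\|f\|_2\leq C\sqrt{\cD\,\cE(f)},
\]
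that is $\cE(f)\leq C\cD$.
Now \eqref{EI} yields $\int_s^\infty\cE(f)\,dt\leq C\cE(f(s))$ for a.e. $s$.
This integral therefore decays exponentially and, by \eqref{EI} again, so does $\cE(f(t))$.

For a.e. $s$ we have $\cE(f_n(s))\to\cE(f(s))$.
By \eqref{EE}, $\cE(f_n(s))$ bounds both the energy and the total dissipation of $f_n$ after the time $s$.
Fix $r\in(0,1]$ with $r^2\Theta\leq\lambda_1^2/2$, where $\lambda_1$ belongs to $M=1$.
If $s$ is large, then Corollary \ref{C:it} applies, with $\ell_n=0$, in every backward cylinder of radius $r$ that lies in $[t>s]$.
Hence $f_x$ is uniformly H\"older continuous for large times.
Interpolation with the exponential decay of $H$ completes the proof.

$(ii)$ Let $e_0:=-\cE(f_0)>0$ and $e(t):=e_0+\int_0^t\cD\,d\tau$.
By \eqref{EI},
\begin{equation}\label{ee}
e(t)\leq-\cE(f(t))\leq\frac{|\Theta|}2\|f(t)\|_2^2\leq CH(t)^2.
\end{equation}
The two upper bounds in \eqref{SD} give, for a.e. $t$,
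\[
\int_\s qf\,dx\geq-2\cE(f)\geq2e_0\qquad\text{and}\qquad\int_\s qf\,dx\geq\frac{|\Theta|}2\|f\|_2^2-2\pi.
\]
Combining them, we get $\int_\s qf\,dx\geq c\|f\|_2^2$ for some $c>0$, and thus $\|q\|_2\geq c\|f\|_2$.
In view of \eqref{qq} and \eqref{ee}, there is $c'>0$ such that
\[
\dot e=\cD\geq\frac{c'e}{1+H}\qquad\text{for a.e. $t$.}
\]
If $H(t)=o(t)$, then $e$ grows faster than any power of $t$.
This contradicts \eqref{ee}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CKN82} L.~Caffarelli, R.~Kohn, and L.~Nirenberg. Partial regularity of suitable weak solutions of the Navier--Stokes equations. \emph{Comm. Pure Appl. Math.}, 35:771--831, 1982.

\bibitem{CHN26} K.~Chen, R.~Hu, and Q.-H. Nguyen. Schauder-type estimates and log-critical well-posedness for the two-phase Muskat problem with surface tension. arXiv:2606.12388, 2026.

\bibitem{CGSV17} P.~Constantin, F.~Gancedo, R.~Shvydkoy, and V.~Vicol. Global regularity for 2D Muskat equations with finite slope. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 34:1041--1074, 2017.

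\bibitem{DK26} H.~Dong and H.~Kwon. Global well-posedness of the one-phase Muskat problem with surface tension. arXiv:2604.06545, 2026.

\bibitem{Ev86} L.~C. Evans. Quasiconvexity and partial regularity in the calculus of variations. \emph{Arch. Ration. Mech. Anal.}, 95:227--252, 1986.

\bibitem{FH20} J.~Fischer and S.~Hensel. Weak-strong uniqueness for the Navier--Stokes equation for two fluids with surface tension. \emph{Arch. Ration. Mech. Anal.}, 236:967--1087, 2020.

\bibitem{HS24} S.~Hensel and K.~Stinson. Weak solutions of Mullins--Sekerka flow as a Hilbert space gradient flow. \emph{Arch. Ration. Mech. Anal.}, 248, 2024.

\bibitem{JKM21} M.~Jacobs, I.~Kim, and A.~R. M\'esz\'aros. Weak solutions to the Muskat problem with surface tension via optimal transport. \emph{Arch. Ration. Mech. Anal.}, 239:389--430, 2021.

\bibitem{KT14} K.~Kasai and Y.~Tonegawa. A general regularity theory for weak mean curvature flow. \emph{Calc. Var. Partial Differential Equations}, 50:1--68, 2014.

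\bibitem{La24} O.~Lazar. Global well-posedness of arbitrarily large Lipschitz solutions for the Muskat problem with surface tension. arXiv:2407.09444, 2024.

\bibitem{Le34} J.~Leray. Sur le mouvement d'un liquide visqueux emplissant l'espace. \emph{Acta Math.}, 63:193--248, 1934.

\bibitem{LT78} A.~Lichnewsky and R.~Temam. Pseudosolutions of the time-dependent minimal surface problem. \emph{J. Differential Equations}, 30:340--364, 1978.

\bibitem{Li98} F.~Lin. A new proof of the Caffarelli--Kohn--Nirenberg theorem. \emph{Comm. Pure Appl. Math.}, 51:241--257, 1998.

\bibitem{MM23} A.-V. Matioc and B.-V. Matioc. A new reformulation of the Muskat problem with surface tension. \emph{J. Differential Equations}, 350:308--335, 2023.

\bibitem{Ma19} B.-V. Matioc. The Muskat problem in two dimensions: equivalence of formulations, well-posedness, and regularity results. \emph{Anal. PDE}, 12:281--332, 2019.

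\bibitem{Ma20} B.-V. Matioc. Well-posedness and stability results for some periodic Muskat problems. \emph{J. Math. Fluid Mech.}, 22, 2020.

\bibitem{Mu34} M.~Muskat. Two fluid systems in porous media. The encroachment of water into an oil sand. \emph{Physics}, 5:250--264, 1934.

\bibitem{Ng20} H.~Q. Nguyen. On well-posedness of the Muskat problem with surface tension. \emph{Adv. Math.}, 374:107344, 2020.

\bibitem{NC88} A.~Novick-Cohen. On the viscous Cahn--Hilliard equation. In \emph{Material Instabilities in Continuum Mechanics}, pages 329--342. Oxford Univ. Press, 1988.

\bibitem{Ot98} F.~Otto. Dynamics of labyrinthine pattern formation in magnetic fluids: a mean-field theory. \emph{Arch. Ration. Mech. Anal.}, 141:63--103, 1998.

\bibitem{OR19} W.~S. O\.za\'nski and J.~C. Robinson. Partial regularity for a surface growth model. \emph{SIAM J. Math. Anal.}, 51:228--255, 2019.

\end{thebibliography}
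\end{document}
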